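\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{mainproposition}[maintheorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Pos}{\mathcal P}
\newcommand{\kk}{\mathfrak k}
\newcommand{\Th}{\widehat T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
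\DeclareMathOperator{\inter}{int}

\title{Prescribed metrics and Ricci-flat hypersurface data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C42, 53C25, 83C05, 58J05}
\keywords{Hypersurfaces, isometric embeddings, Einstein constraint
equations, convex integration}

\begin{document}

\begin{abstract}
We determine a large class of Riemannian manifolds that occur as
hypersurfaces of Einstein manifolds. In dimension $n\geq3$, every smooth
metric of bounded scalar curvature admits a shape operator satisfying
the Einstein constraint equations, for either ambient signature and any
Einstein constant. Every such manifold, and in particular every closed
one, is therefore a Cauchy hypersurface of a vacuum spacetime. In the
real analytic category, every closed Riemannian manifold of dimension at
least three embeds isometrically, with codimension one, in a Ricci-flat
Riemannian manifold. This is a global version of the Campbell--Magaard
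theorem. The proof adds rapidly rotating transverse tensors to the
momentum and corrects each addition to an exact smooth solution, using
elliptic estimates that are uniform in the frequency. Examples show that
the hypotheses on dimension, scalar curvature and analyticity cannot be
removed.
\end{abstract}

\maketitle

\section{Introduction}

The hypersurface problem for Einstein manifolds asks whether a given
Riemannian manifold $(M^n,g)$ embeds isometrically in some
$(Z^{n+1},\bar g)$ with $\Ric_{\bar g}=\Lambda\bar g$. The ambient metric
is one of the unknowns, and it may be Riemannian or Lorentzian. Taking
traces of the Gauss and Codazzi equations, one finds that the shape
operator $W$ satisfies the constraint equations
\begin{align}
\dv W&=d\tr(W),\label{eq:mom}\\
(\tr(W))^2-\tr(W^2)&=\pm\bigl(\Scal_g-(n-1)\Lambda\bigr),\label{eq:ham}
\end{align}
with the upper sign in the Riemannian case. These conditions are also
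sufficient. This was proved by Choquet-Bruhat \cite{FB,CB} for smooth
data in the Lorentzian case, and by Koiso \cite{Koiso} for real analytic
data in the Riemannian case. The problem is thus to solve
\eqref{eq:mom}--\eqref{eq:ham} for $W$ when $g$ is prescribed.

Spinors place this problem on the same scale as its Euclidean
counterpart. A generalised Killing spinor for $(g,W)$ implies the
Riemannian constraints with $\Lambda=0$, and
Ammann--Moroianu--Moroianu \cite{AMM} showed that, for analytic data, it
extends to a parallel spinor of the Ricci-flat ambient metric.
Forster--Lawn \cite{FL} proved that for $n\geq4$, once the number of
such spinors exceeds half the rank of the spinor bundle, the full
Euclidean Gauss--Codazzi equations hold. Very few metrics meet that
condition. Here we consider the other end of the scale, where only the
constraints are imposed, and ask what restrictions on $g$ remain.

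For local analytic questions there are none. This is the theorem of
Campbell \cite{Campbell} and Magaard \cite{Magaard}, extended to
arbitrary $\Lambda$ by Dahia--Romero \cite{DR}. It rests on the
Cauchy--Kowalevski theorem and gives no information about a whole closed
manifold. R\'acz \cite{Racz} rewrote the constraints for a prescribed
metric as a hyperbolic system coupled to an algebraic equation, which
yields local smooth solutions.

The known global methods either change the metric or stay near a given
solution. The conformal method prescribes only the conformal class of
$g$; see \cite{BI}. Witt \cite{Witt} showed that every closed
three-manifold carries some vacuum data. In their work on the thin
sandwich problem, Bartnik--Fodor \cite{BF} showed that the metric can be
varied freely near a solution at which $\tr(W)g-W$ is definite and a
further non-degeneracy condition holds; see \cite{ADRL} for higher
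dimensions. Global Ricci-flat embeddings of arbitrary metrics have
required larger codimension. Besides Nash's theorem \cite{Nash56}, there
are the semi-Riemannian embeddings of closed $n$-manifolds in dimension
$2n+2$ of Avalos--Dahia--Romero \cite{ADR}, and Bryant's embeddings of
closed oriented analytic three-manifolds in Calabi--Yau threefolds
\cite{Bryant}. To our knowledge, it has remained open whether
codimension one suffices. We show that it does.

\begin{maintheorem}[The constraints for a prescribed metric]
\label{thm:A}
Let $(M^n,g)$ be a smooth Riemannian manifold of dimension $n\geq3$, and
let $f$ be a bounded smooth function. There is a smooth symmetric
endomorphism field $W$ such that
\[
\dv W=d\tr(W),\qquad (\tr(W))^2-\tr(W^2)=f,\qquad
|W|^2\leq C_n\sup|f|,
\]
where $C_n$ depends only on $n$. If $M$ is closed and $g$ and $f$ are
real analytic, then $W$ can be chosen real analytic.
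\end{maintheorem}

No completeness, orientability or other topological hypothesis is
needed. The bound is optimal up to the constant, because the second
equation forces $|f|\leq(n-1)|W|^2$. On a closed manifold, we can also
prescribe $d\tr(W)-\dv W$, subject only to the necessary orthogonality
to Killing fields (Corollary~\ref{cor:sources}). The two extension
theorems turn Theorem~\ref{thm:A} into embedding theorems.

\begin{maintheorem}[Lorentzian embedding in the smooth category]
\label{thm:B}
Let $(M^n,g)$ be a smooth Riemannian manifold with $n\geq3$ and bounded
scalar curvature, and let $\Lambda\in\R$. Then $(M,g)$ is isometric to a
Cauchy hypersurface of a globally hyperbolic Lorentzian manifold with
$\Ric_{\bar g}=\Lambda\bar g$.
\end{maintheorem}

In particular, the vacuum Einstein equations place no restriction on the
geometry of a closed universe at one instant.

\begin{maintheorem}[Riemannian embedding in the analytic category]
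\label{thm:C}
Let $(M^n,g)$ be a closed real analytic Riemannian manifold with
$n\geq3$, and let $\Lambda\in\R$. For some $t_0>0$ there is a real
analytic Riemannian metric $\bar g=dt^2+g_t$ on $(-t_0,t_0)\times M$ with
$g_0=g$ and $\Ric_{\bar g}=\Lambda\bar g$.
\end{maintheorem}

We make no assertion about the holonomy of $\bar g$. Each hypothesis of
the last two theorems is needed, already for $\Lambda=0$.

\begin{mainproposition}[Failure without the hypotheses]
\label{prop:D}
\leavevmode
\begin{enumerate}
\item[(i)] Theorems~\ref{thm:B} and~\ref{thm:C} fail for $n=2$.
\item[(ii)] For $n\geq4$, there is a complete smooth metric on
$\R\times T^{n-1}$ which is not induced on a spacelike hypersurface of
any Ricci-flat Lorentzian manifold.
\item[(iii)] For $n\geq3$, there are a real analytic metric on
$\R^n\setminus\{0\}$ and a smooth metric on $S^n$ which are not induced
on a hypersurface of any Ricci-flat Riemannian manifold.
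\end{enumerate}
\end{mainproposition}

In the proof of Theorem~\ref{thm:A}, we work with the momentum
$T=\tr(W)g-W$. The constraints say that $T$ is divergence-free and takes
values in a level set of a Lorentzian quadratic form $Q$. Starting from
$T=g$, we add rapidly oscillating tensors transverse to their direction
of oscillation. These lower $Q$ and are close to divergence-free tensors.
This device is the spiral of Nash \cite{Nash54}, and in dimension three we
also use corrugations in the manner of Kuiper \cite{Kuiper} and Gromov
\cite{Gromov}. Analogous waves were used for the Euler equations by De
Lellis--Sz\'ekelyhidi \cite{DLS}. In relativity, high-frequency solutions
go back to Choquet-Bruhat \cite{CB69}, and Touati \cite{Touati}
constructed high-frequency solutions of the constraints in which the
metric oscillates as well.

An infinite iteration of spirals would produce only a rough solution.
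Instead, we make each spiral exact by an elliptic correction, so that
finitely many steps suffice on every compact set. The linear operator is
essentially that of Bartnik--Fodor, and is elliptic when $T$ is definite.
There are two main points. We can bring $Q(T)$ arbitrarily close to zero
while keeping $T$ uniformly positive, so that the remaining spirals have
small amplitude. Each spiral then creates, on its own support, the
non-degeneracy needed to correct it.

Section~\ref{sec:conv} introduces the quadratic form and the transverse
oscillations, and Section~\ref{sec:examples} proves
Proposition~\ref{prop:D}. Approximate solutions are constructed in
Section~\ref{sec:approx} and made exact in Section~\ref{sec:exact}.
Section~\ref{sec:analytic} deals with analytic data.
Appendix~\ref{app} contains the uniform elliptic estimates.

\section{The momentum tensor and transverse oscillations}
\label{sec:conv}

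We may assume that $M$ is connected. We identify symmetric two-tensors
with endomorphisms and vectors with one-forms, and $|\cdot|$ is the
Hilbert--Schmidt norm. We write
\[
\dv T=\sum_i(\nabla_{e_i}T)(e_i),\qquad \D X=\tfrac12\mathcal L_Xg,
\]
so that $\D$ is the formal adjoint of $-\dv$ and its kernel consists of
the Killing fields.

\subsection{The quadratic form}

The map $W\mapsto T=\tr(W)g-W$ has inverse
\[
T\longmapsto\Th:=\frac{\tr T}{n-1}\,g-T.
\]
Define a symmetric bilinear form by
\[
Q(T,T'):=\langle\Th,T'\rangle
=\frac{\tr T\,\tr T'}{n-1}-\langle T,T'\rangle,\qquad Q(T):=Q(T,T).
\]
The equations of Theorem~\ref{thm:A} become
\begin{equation}
\dv T=0,\qquad Q(T)=f.
\label{eq:main}
\end{equation}
We have $Q(g)=n/(n-1)$, and $Q(\sigma)=-|\sigma|^2$ on the
$Q$-orthogonal complement of $g$, which consists of the trace-free
tensors. Thus $Q$ is Lorentzian. For a unit vector $\xi$, put
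$P_\xi=g-\xi\otimes\xi$. Then
\begin{equation}
Q(T,P_\xi)=\langle\Th,P_\xi\rangle=T(\xi,\xi).
\label{eq:P}
\end{equation}
In particular $P_\xi$ is null.

\begin{lemma}
\label{lem:alg}
\leavevmode
\begin{enumerate}
\item[(i)] If $Q(T)>0$, then $T$ is definite and
$|\tr T|\geq\sqrt{Q(T)}$.
\item[(ii)] Suppose that $b^{-1}g\leq T\leq bg$. For a unit vector $\xi$
and any vector $Y$, let $Z$ be the component of
$\xi\odot Y=\frac12(\xi\otimes Y+Y\otimes\xi)$ orthogonal to $\Th$. Then
$|Y|\leq C|Z|$, where $C$ depends only on $n$ and $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
A timelike vector is never orthogonal to a non-zero null vector. Hence
$Q(T)>0$ and \eqref{eq:P} give $T(\xi,\xi)\neq0$ for all unit $\xi$. The
trace bound follows from the definition of $Q$.

For (ii), write $\xi\odot Y=Z+u\Th$ and take the inner product with
$P_\xi$. This gives $u\,T(\xi,\xi)=-\langle Z,P_\xi\rangle$. Thus
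$|\xi\odot Y|\leq C|Z|$, while $|\xi\odot Y|^2\geq\frac12|Y|^2$.
\end{proof}

Let $\Pos$ be the set of smooth symmetric tensor fields on $M$ with
\[
\tfrac1{40}\,g\leq T\leq4g.
\]

\subsection{Phases and spirals}

Every open cover of $M$ is refined by the open stars of the vertices of a
triangulation. These form a countable, locally finite cover by
contractible, relatively compact sets, and no point lies in more than
$n+1$ of them. We call this a \emph{star cover}.

A \emph{phase} on an open set $U$ is a smooth function $\phi$ without
critical points. We write $\xi=\nabla\phi/|\nabla\phi|$, and call a
symmetric tensor $E$ \emph{transverse} if $E(\xi)=0$. The transverse
trace-free tensors form a bundle of rank $n(n-1)/2-1\geq2$.

\begin{lemma}
\label{lem:spiral}
Let $T\in\Pos$, and let $\phi$ be a phase on a contractible set $U$.
There are smooth transverse tensors $A,B$ on $U$ with
\[
Q(A)=Q(B)=-1,\qquad Q(A,B)=Q(T,A)=Q(T,B)=0,
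\]
and $|A|+|B|\leq C_1$, where $C_1$ depends only on $n$.
\end{lemma}

\begin{proof}
Choose orthonormal transverse trace-free tensors $A_0,B_0$ on $U$. By
\eqref{eq:P}, the transverse tensor $P_\xi$ is $Q$-orthogonal to every
transverse tensor. We may therefore take
\[
A=A_0-\frac{Q(T,A_0)}{T(\xi,\xi)}P_\xi,\qquad
B=B_0-\frac{Q(T,B_0)}{T(\xi,\xi)}P_\xi.\qedhere
\]
\end{proof}

For $a\in C_c^\infty(U)$ and $\lambda\geq1$, the associated
\emph{spiral} is
\begin{equation}
T_\lambda:=T+a\bigl(\cos(\lambda\phi)A+\sin(\lambda\phi)B\bigr).
\label{eq:spiral}
\end{equation}
It satisfies
\begin{equation}
Q(T_\lambda)=Q(T)-a^2,\qquad |T_\lambda-T|\leq C_1|a|.
\label{eq:spiralQ}
\end{equation}

\subsection{Restoring the divergence equation}

We use the following case of a theorem of Delay \cite{Delay}. Let
$\Omega$ be a connected, relatively compact open set with smooth
boundary. If a vector field $\zeta\in C_c^\infty(\Omega)$ is
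$L^2$-orthogonal to the Killing fields of $\Omega$, then $\zeta=\dv R$
for a smooth symmetric tensor $R$ on $M$ supported in $\overline\Omega$.

For $\zeta$ supported in a fixed compact subset of $\Omega$, the open
mapping theorem for Fr\'echet spaces gives constants $k$ and $C$ such
that $R$ can be chosen with
\begin{equation}
\|R\|_{C^1}\leq C\|\zeta\|_{C^k}.
\label{eq:delay}
\end{equation}

\begin{lemma}
\label{lem:osc}
Let $\phi$ be a phase on a connected open set $U$. Let $E(x,\theta)$ be a
smooth transverse tensor which is $2\pi$-periodic with mean zero in
$\theta$, and vanishes for $x$ outside a compact subset of $U$. Put
$E_\lambda(x)=E(x,\lambda\phi(x))$. For $\lambda\geq1$ there are smooth
symmetric tensors $R_\lambda$, supported in a fixed compact subset of
$U$, such that
\[
\dv(E_\lambda+R_\lambda)=0,\qquad
|R_\lambda|+\lambda^{-1}|\nabla R_\lambda|\leq C\lambda^{-1}.
\]
\end{lemma}

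\begin{proof}
Set $E^{(0)}=E$. Given $E^{(m)}$ of mean zero, let $V$ be the
$\theta$-primitive of $-\dv_xE^{(m)}$ with mean zero, and put
\[
E^{(m+1)}=|\nabla\phi|^{-1}
\bigl(\xi\otimes V+V\otimes\xi-\langle V,\xi\rangle\,\xi\otimes\xi\bigr).
\]
Then $\partial_\theta E^{(m+1)}(\nabla\phi)=-\dv_xE^{(m)}$. Since
$E(\nabla\phi)=0$, the divergence of the following sum telescopes:
\[
\dv\sum_{m=0}^{k+1}\lambda^{-m}E^{(m)}_\lambda
=\lambda^{-k-1}\bigl(\dv_xE^{(k+1)}\bigr)_\lambda.
\]
Choose $\Omega$, with closure in $U$, containing the supports, and take
$k$ as in \eqref{eq:delay}. The right-hand side is $O(\lambda^{-1})$ in
$C^k$. It is orthogonal to the Killing fields of $\Omega$, being the
divergence of a compactly supported tensor. Hence it equals $\dv R'$ with
$\|R'\|_{C^1}=O(\lambda^{-1})$, and we take
$R_\lambda=\sum_{m=1}^{k+1}\lambda^{-m}E^{(m)}_\lambda-R'$.
\end{proof}

\section{Obstructions to Ricci-flat embeddings}
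\label{sec:examples}

This section proves Proposition~\ref{prop:D}. It is not used in the rest
of the paper.

\subsection{Surfaces}

For $n=2$ and $\Lambda=0$, equation \eqref{eq:ham} reads $\det W=\pm K$,
where $K$ is the Gaussian curvature. Take a closed hyperbolic surface in
the Riemannian case and the round sphere in the Lorentzian case. Then
$\det W<0$ everywhere. After passing to a double cover on which the
normal is defined, the positive eigenspaces of $W$ form a line field.
This is impossible when the Euler characteristic is non-zero.

\subsection{Unbounded scalar curvature}

Suppose that the right-hand side $f$ of \eqref{eq:ham} is positive. By
Lemma~\ref{lem:alg}, there is a unique choice of unit normal for which
$T$ is positive definite, and then $\tr T\geq\sqrt f$. Let $X$ be a
vector field with $\D X\geq\kappa g$ for a positive function $\kappa$.
On a compact domain $D$ with outward normal $\nu$, the divergence theorem
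gives
\begin{equation}
\int_D\kappa\sqrt f\leq\int_D\langle T,\D X\rangle
=\int_{\partial D}T(X,\nu).
\label{eq:flux}
\end{equation}

For the Lorentzian example, let $n\geq4$. On
$\R\times(\R/2\pi\mathbb Z)^{n-1}$, take the complete metric
\[
g=dt^2+e^{-2t}\bigl(e^{2u}dx_1^2+e^{-2u}dx_2^2+dx_3^2+\dots+dx_{n-1}^2\bigr),
\qquad
u=\sum_{k\geq1}\psi(t-k)\sin(N_kx_3).
\]
Here $0\neq\psi\in C_c^\infty((0,1))$ satisfies $|\psi'|\leq\frac12$, and
the $N_k\geq e^{nk}$ are integers. The formula for a multiply warped
product gives
\[
f=-\Scal_g=n(n-1)+2|du|^2,
\]
so $\sqrt f\geq e^t|\partial_3u|$. For $X=-e^{-t}\partial_t$, the
eigenvalues of $\D X$ are $e^{-t}$ and $e^{-t}(1\pm\partial_tu)$. We may
therefore take $\kappa=\frac12e^{-t}$.

Apply \eqref{eq:flux} to $\{0\leq t\leq t_1\}$. The boundary term at
$t_1$ is negative, so the left-hand side stays bounded as
$t_1\to\infty$. However, the slab $\{k\leq t\leq k+1\}$ contributes at
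least a fixed multiple of $N_ke^{-(n-1)k}$. This is a contradiction.

For the Riemannian example, let $n\geq3$ and take
\[
g=\frac{dw^2}{1+w^{2-2n}}+w^2g_{S^{n-1}},\qquad 0<w<\infty.
\]
Then $f=\Scal_g=n(n-1)w^{-2n}$. If $t$ denotes radial arc length, the
field $X=w\,\partial_t$ satisfies $\D X=\kappa g$ with $\kappa=dw/dt$. On
$\{w_0\leq w\leq1\}$, the inner boundary term in \eqref{eq:flux} is
negative. The left-hand side is a positive multiple of
$\int_{w_0}^1w^{-1}dw$, which is unbounded as $w_0\to0$.

\subsection{Non-analytic metrics}

The last example is a variant of a non-extension argument in \cite{AMM}.
Choose a metric on $S^n$, close to the round one, which is conformally
flat on some non-empty open set but not everywhere. By the solution of
the Yamabe problem \cite{LP}, it is conformal to a metric $g$ of constant
positive scalar curvature.

Suppose that $(S^n,g)$ is a hypersurface of a Ricci-flat Riemannian
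manifold. The ambient metric is analytic in harmonic coordinates
\cite{DK}. Locally the hypersurface is the graph of a smooth function,
and $Q(T)=\Scal_g$ is a second-order equation for this function with
analytic coefficients. The leading coefficient of its linearisation is a
non-zero multiple of $T$, which is definite by Lemma~\ref{lem:alg}. The
graph is therefore analytic \cite{Morrey58}, and $g$ is analytic in
suitable local coordinates. Its Weyl tensor, or its Cotton tensor if
$n=3$, vanishes on an open set and hence everywhere. This contradiction
completes the proof of Proposition~\ref{prop:D}.

\section{Positive approximate solutions}
\label{sec:approx}

From now on $n\geq3$. We first bring $Q(T)$ close to zero while keeping
$T$ uniformly positive. Uniformity is not automatic, since the boundary
of the cone $\{Q>0\}$ contains the degenerate tensors $P_\xi$.

Call a symmetric tensor field \emph{$\eps$-solenoidal} if it differs, by
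at most $\eps$ at every point, from a smooth divergence-free one. By
Lemma~\ref{lem:osc}, the tensor $E_\lambda$ there is $\eps$-solenoidal
when $\lambda$ is large.

\begin{lemma}
\label{lem:sigma}
For every $\eps\in(0,\frac1{100})$ there is a smooth, trace-free,
$\eps$-solenoidal tensor $\sigma$ with
\[
\Bigl|\,|\sigma|^2-\frac n{n-1}\Bigr|\leq\eps,\qquad
\sigma\geq-0.93\,g.
\]
\end{lemma}

\subsection{Dimension three}

\begin{proof}[Proof of Lemma~\ref{lem:sigma} for $n=3$]
Every three-manifold satisfies $w_2=w_1^2$, by Wu's formula applied to
the doubles of compact domains. Hence $TM\otimes\det TM$ has
$w_1=w_2=0$, and is trivial. It follows that $M$ has an orthonormal frame
$e_1,e_2,e_3$ defined up to a common sign. The complex tensor
\[
H=\tfrac{\sqrt3}2\,(e_1-ie_2)\otimes(e_1-ie_2)
\]
is globally defined. If $|u|=1$, then $\sigma=\operatorname{Re}(uH)$ has
eigenvalues $0,\pm\sqrt3/2$, and so $|\sigma|^2=3/2$. It remains to
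choose the function $u$.

Take a star cover $(U_j)$ with phases $\phi_j$ whose unit gradients
$\xi_j$ are within $\eps$ of $\pm e_3$. The transverse tensors
$H_j=P_{\xi_j}HP_{\xi_j}$ satisfy $|H_j-H|\leq C\eps$, with an absolute
constant $C$. Let
\[
J_0(\alpha)=\frac1{2\pi}\int_0^{2\pi}e^{i\alpha\sin\theta}\,d\theta
\]
be the Bessel function. Choose real functions
$\alpha_j\in C_c^\infty(U_j)$ such that, at every point, at least one of
them takes as its value a zero of $J_0$. Define
\[
u_j=\prod_{l\leq j}e^{i\alpha_l\sin(\lambda_l\phi_l)}
\prod_{l>j}J_0(\alpha_l),\qquad
u=\prod_le^{i\alpha_l\sin(\lambda_l\phi_l)}.
\]
The products are locally finite. Since $u_0=0$, we have
$u=\sum_{j\geq1}(u_j-u_{j-1})$. Moreover,
\[
u_j-u_{j-1}=v_j\bigl(e^{i\alpha_j\sin(\lambda_j\phi_j)}-J_0(\alpha_j)\bigr),
\]
where $|v_j|\leq1$ and $v_j$ involves only the frequencies
$\lambda_1,\dots,\lambda_{j-1}$.

Lemma~\ref{lem:osc} applies to
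$\operatorname{Re}((u_j-u_{j-1})H_j)$. Choosing the $\lambda_j$
successively, we make this tensor $2^{-j}\eps$-solenoidal. At most four
of these terms are non-zero at any point, so $\sigma$ is
$(8C+1)\eps$-solenoidal. Since $\eps$ was arbitrary, the claim follows.
\end{proof}

\subsection{Higher dimensions}

For $n\geq4$ there need not be a global line field. We instead increase
$|\sigma|$ in small stages. Wherever the lowest eigenvalue is close to
$-1$, we oscillate in the direction of its eigenvector, which leaves that
eigenvalue almost unchanged.

\begin{lemma}
\label{lem:stage}
Let $n\geq4$, $\beta\geq0.92$, $\eps\in(0,\frac1{100})$ and
$0<\rho\sqrt{n+1}\leq\frac1{100}$. Let $\sigma$ be smooth and trace-free,
with $|\sigma|^2\leq1.4$ and $\sigma\geq-\beta g$. There is a smooth,
trace-free, $\eps$-solenoidal tensor $\Delta$ such that
\[
\bigl|\,|\sigma+\Delta|^2-|\sigma|^2-\rho^2\bigr|\leq\eps,\qquad
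\sigma+\Delta\geq-(\beta+\eps)g.
\]
\end{lemma}

\begin{proof}
Let $\mu_1\leq\mu_2$ be the two lowest eigenvalues of $\sigma$. If
$\mu_2<0$, then $2\mu_2^2\leq1.4$, so in all cases $\mu_2\geq-0.84$. In
particular, $\mu_1$ is simple wherever $\mu_1<-0.9$. We can therefore
choose a star cover $(U_j)$ with phases $\phi_j$ such that each $U_j$ is
of one of two types:
\begin{enumerate}
\item[(I)] $\mu_1>-0.91$ on $U_j$;
\item[(II)] $\mu_1<-0.9$ on $U_j$, and $\xi_j$ is everywhere within
$\eps$ of a unit eigenvector for $\mu_1$.
\end{enumerate}
Take non-negative $\psi_j\in C_c^\infty(U_j)$ with $\sum\psi_j^2=1$. Set
$\sigma_0=\sigma$ and $\sigma_j=\sigma_{j-1}+\Delta_j$, where
\[
\Delta_j=\rho\psi_j\bigl(\cos(\lambda_j\phi_j)A_j
+\sin(\lambda_j\phi_j)B_j\bigr)
\]
is chosen as follows.

The transverse trace-free bundle over $U_j$ is trivial, of rank
$n(n-1)/2-1>n$. By Sard's theorem, the projection of $\sigma_{j-1}$ to
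this bundle is within $\eps$ of a nowhere vanishing section. Let
$A_j,B_j$ be smooth orthonormal sections orthogonal to the latter. Then
$|\langle\sigma_{j-1},A_j\rangle|$ and
$|\langle\sigma_{j-1},B_j\rangle|$ are at most $\eps$, and hence
\[
\bigl|\,|\sigma_j|^2-|\sigma_{j-1}|^2-\rho^2\psi_j^2\bigr|
\leq4\rho\psi_j\eps.
\]
Choose $\lambda_j$ so that $\Delta_j$ is $2^{-j}\eps$-solenoidal, and put
$\Delta=\sum\Delta_j$. Since
$\sum|\Delta_j|=\rho\sum\psi_j\leq0.01$, the first assertion follows by
summation.

At a point lying in a set of type (I), we have
$\sigma+\Delta\geq-0.92\,g$. At any other point, let $v$ be a unit
eigenvector for $\mu_1$. Since $\Delta_j(\xi_j)=0$, we have
$|\Delta(v)|\leq0.01\eps$. Thus $\Delta$ differs from $P_v\Delta P_v$ by
at most $\eps$. The tensor $\sigma+P_v\Delta P_v$ has eigenvalue
$\mu_1\geq-\beta$ on $v$ and is at least $-0.85\,g$ on $v^\perp$. This
proves the second assertion.
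\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sigma} for $n\geq4$]
Choose an integer $k$ so large that $\rho^2=n/((n-1)k)$ is allowed in
Lemma~\ref{lem:stage}. Starting from $\sigma=0$ and $\beta=0.92$, apply
that lemma $k$ times with tolerance $\eps/k$. Throughout, we have
$|\sigma|^2\leq\frac43+\eps\leq1.4$.
\end{proof}

\begin{proposition}
\label{prop:approx}
For every $\delta\in(0,\frac1{10})$ there is a smooth divergence-free
tensor $T$ on $M$ with
\[
\tfrac1{20}\,g\leq T\leq3g,\qquad 2\delta<Q(T)<3\delta.
\]
\end{proposition}

\begin{proof}
Define $t\in(0,\frac18)$ by $\frac n{n-1}(2t+t^2)=\frac52\delta$. Take
$\sigma$ from Lemma~\ref{lem:sigma}, and a divergence-free $\sigma'$
within $\eps$ of it. Since
\[
Q\bigl((1+t)g+\sigma\bigr)=\tfrac n{n-1}(1+t)^2-|\sigma|^2,
\]
the tensor $T=(1+t)g+\sigma'$ has the required properties when $\eps$ is
small.
\end{proof}

\section{Exact spirals and the smooth embedding theorem}
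\label{sec:exact}

The defect $Q(T)-f$ that remains is small and positive, and we remove it
by spirals. The divergence correction $R_\lambda$ spoils the identity
\eqref{eq:spiralQ}, so a further correction is needed. We require it to
restore that identity only near the set where the defect has already been
removed.

\subsection{The linearised problem}

Fix the following data:
\begin{itemize}
\item a compact connected domain $D\subset M$ with smooth, possibly
empty, boundary;
\item a compact set $L\subset\inter D$;
\item a smooth function $\chi:M\to[0,1]$ supported in $L$, and the set
$N=\{\chi=1\}$.
\end{itemize}
Put $p=2n$. We write $\|\cdot\|_q$ and $\|\cdot\|_{k,q}$ for the $L^q$ and
$W^{k,q}$ norms on $D$, and $\kk$ for the space of Killing fields of $D$.
For positive definite $T$, define
\[
\pi_TZ=Z-\chi\,\frac{\langle Z,\Th\rangle}{|\Th|^2}\,\Th,\qquad
\E_T(X)=\int_D\langle\pi_T\D X,\D X\rangle.
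\]
If $Z=Z^\perp+u\Th$ with $Z^\perp$ orthogonal to $\Th$, then
\begin{equation}
\langle\pi_TZ,Z\rangle=|Z^\perp|^2+(1-\chi)u^2|\Th|^2.
\label{eq:energy}
\end{equation}
For a symmetric tensor $F\in W^{1,p}$ supported in $L$, we consider the
equation
\begin{equation}
\int_D\langle\pi_T\D X+F,\D Y\rangle=0
\qquad\text{for all }Y\in W^{1,2}(D).
\label{eq:weak}
\end{equation}
It says that $\pi_T\D X+F$ is divergence-free and annihilates the normal
along $\partial D$.

\begin{proposition}[Uniform estimates]
\label{prop:est}
There is $\eta\in(0,\frac1{80})$, depending only on $n$, with the
following property. Given $T_0\in\Pos$ and $D,L,\chi$, there is a
constant $C$ such that, for all smooth $T$ with $|T-T_0|\leq\eta$,
\begin{equation}
\|X\|_{1,2}^2\leq C\bigl(\E_T(X)+\|X\|_2^2\bigr)
\qquad\text{for all }X\in W^{1,2}(D).
\label{eq:garding}
\end{equation}
Every solution $X\in W^{1,2}(D)$ of \eqref{eq:weak} lies in $W^{2,p}(D)$
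and satisfies
\begin{align}
\|X\|_{1,p}&\leq C\bigl(\|F\|_p+\|X\|_{1,2}\bigr),\label{eq:W1p}\\
\|X\|_{2,p}&\leq C\bigl(\|F\|_{1,p}
+(1+\|\nabla T\|_\infty)\|X\|_{1,p}\bigr).\label{eq:W2p}
\end{align}
On any closed collar of $\partial D$ disjoint from $L$, the solution is
smooth and $\|X\|_{C^k}\leq C_k\|X\|_{1,2}$ for all $k$.
\end{proposition}

The proof is given in Appendix~\ref{app}. What matters is that $\eta$
does not depend on how rapidly $T_0$ oscillates, and that $C$ does not
depend on $T$.

\begin{definition}
A positive definite tensor $T$ is \emph{regular on $(D,N')$}, for a
subset $N'\subset D$, if the conditions
\[
X\in W^{1,2}(D),\qquad \D X=u\Th,\qquad u=0\ \text{outside }N'
\]
imply $u=0$.
\end{definition}

Regularity persists when $D$ is enlarged or $N'$ is shrunk, and it is
automatic when $N'$ is empty. By \eqref{eq:energy}, $T$ is regular on
$(D,N)$ exactly when $\E_T$ vanishes only on $\kk$. For $T\in\Pos$,
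\eqref{eq:garding} and Rellich's theorem show that this is equivalent to
an inequality
\begin{equation}
\|X\|_{1,2}^2\leq b\,\E_T(X)\qquad\text{for all }X\perp\kk,
\label{eq:coercive}
\end{equation}
where orthogonality is in $L^2(D)$.

\subsection{The nonlinear correction}

For $\lambda\geq1$, put
$\|Z\|_{(\lambda)}=\|Z\|_p+\lambda^{-1}\|\nabla Z\|_p$. Since $n/p=1/2$,
the Gagliardo--Nirenberg inequality gives
\begin{equation}
\|Z\|_\infty\leq C\lambda^{1/2}\|Z\|_{(\lambda)},\qquad
\|Z\otimes Z'\|_{(\lambda)}
\leq C\lambda^{1/2}\|Z\|_{(\lambda)}\|Z'\|_{(\lambda)}.
\label{eq:algebra}
\end{equation}

\begin{lemma}
\label{lem:correct}
Given $T_0\in\Pos$, $b\geq1$ and $D,L,\chi$, there is a constant $C_2$
with the following property. Let $\lambda\geq1$, and let $T$ be smooth,
with $|T-T_0|\leq\eta$ and $|\nabla T|\leq b\lambda$ on $D$, and
satisfying \eqref{eq:coercive}. Let $R$ be a smooth symmetric tensor
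supported in $L$ and $h$ a smooth function, with
\[
\eps:=\|R\|_{(\lambda)}+\|h\|_{(\lambda)}\leq C_2^{-1}\lambda^{-1/2}.
\]
Then there are a smooth vector field $X$ and a smooth function $s$ on $D$
such that $S=\pi_T\D X+\chi s\Th$ satisfies
\begin{enumerate}
\item[(i)] $\dv S=\dv R$ on $D$, and $S(\nu)=0$ on $\partial D$;
\item[(ii)] $Q(T+S)=Q(T)+h$ on $N$;
\item[(iii)] $\|S\|_{(\lambda)}+\|X\|_{(\lambda)}
+\|\nabla X\|_{(\lambda)}\leq C_2\eps$.
\end{enumerate}
The tensor $S$ is real analytic on any open subset of $N$ on which $g$,
$T$, $h$ and $\dv R$ are real analytic.
\end{lemma}

\begin{proof}
By \eqref{eq:coercive} and the Lax--Milgram theorem, \eqref{eq:weak} has
a unique solution $X\perp\kk$, and $\|X\|_{1,2}\leq C\|F\|_2$. Estimates
\eqref{eq:W1p} and \eqref{eq:W2p} then give
\begin{equation}
\|X\|_{(\lambda)}+\|\nabla X\|_{(\lambda)}\leq C\|F\|_{(\lambda)}.
\label{eq:linear}
\end{equation}
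Multiplication by $\Th$, $|\Th|^{-2}$ and $\pi_T$ is bounded for
$\|\cdot\|_{(\lambda)}$, uniformly in $\lambda$, because
$|\nabla T|\leq b\lambda$.

For $s\in W^{1,p}(D)$, solve \eqref{eq:weak} with $F=\chi s\Th-R$, and
set $S(s)=\pi_T\D X+\chi s\Th$. Then $S(s)$ satisfies (i), depends
affinely on $s$, and obeys
\[
\|S(s)\|_{(\lambda)}\leq C\bigl(\|s\|_{(\lambda)}+\eps\bigr),\qquad
\|S(s)-S(s')\|_{(\lambda)}\leq C\|s-s'\|_{(\lambda)}.
\]
On $N$ we have $Q(T,S(s))=s|\Th|^2$. Hence (ii) holds if
\begin{equation}
2s|\Th|^2+Q(S(s))=h.
\label{eq:fixed}
\end{equation}
By \eqref{eq:algebra}, the map
$s\mapsto\frac12|\Th|^{-2}\bigl(h-Q(S(s))\bigr)$ is a contraction of a
ball of radius $C\eps$ when $\lambda^{1/2}\eps$ is small. Its fixed point
satisfies \eqref{eq:fixed}, and (iii) follows from \eqref{eq:linear}.

It remains to prove smoothness. By \eqref{eq:algebra}, the quantities
$h$, $s$ and $Z=\pi_T\D X$ are uniformly $O(\lambda^{1/2}\eps)$. For large
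$C_2$, the quadratic equation
\[
2s|\Th|^2+Q(Z+\chi s\Th)=h
\]
therefore expresses $s$ as a smooth function $s(x,Z)$, with
$\partial s/\partial Z=O(\lambda^{1/2}\eps)$. Thus $X$ solves the
quasilinear system
\begin{equation}
\dv\bigl(\pi_T\D X+\chi\,s(x,\pi_T\D X)\,\Th\bigr)=\dv R.
\label{eq:quasi}
\end{equation}
By Lemma~\ref{lem:alg}(ii) and \eqref{eq:energy}, its linearisation at
$X$ satisfies the Legendre--Hadamard condition. Since
$X\in W^{2,p}\subset C^{1,1/2}$, Schauder theory shows that $X$ is smooth
in the interior \cite{Morrey66}. It is smooth near $\partial D$ by
Proposition~\ref{prop:est}. Where the coefficients of \eqref{eq:quasi}
are analytic, so is $X$, by Morrey's theorem \cite{Morrey58}.
\end{proof}

\subsection{Regularity produced by a spiral}

Put $a_0=\eta/(2C_1)$. In this subsection and the next, $T\in\Pos$, the
set $U\subset L$ is open and contractible with a phase $\phi$, and
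$T_\lambda$ is the spiral \eqref{eq:spiral} with $|a|\leq a_0$. Thus
$|T_\lambda-T|\leq\eta/2$.

\begin{lemma}
\label{lem:regular}
Suppose that $T$ is regular on $(D,N\setminus\{a\neq0\})$. Let
$\widetilde T_\lambda$ be smooth tensors with
$\widetilde T_\lambda-T_\lambda\to0$ uniformly as $\lambda\to\infty$.
Then $\widetilde T_\lambda$ satisfies \eqref{eq:coercive} for all large
$\lambda$, with $b$ independent of $\lambda$.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{eq:garding}, there are $\lambda_k\to\infty$ and
$X_k\perp\kk$ with
\[
\|X_k\|_2=1,\qquad \E_{\widetilde T_{\lambda_k}}(X_k)\to0,
\]
and the $X_k$ are bounded in $W^{1,2}$. By \eqref{eq:energy}, we can
write
\begin{equation}
\D X_k=u_k\,\widehat{T_{\lambda_k}}+o(1)\quad\text{in }L^2,
\label{eq:Xk}
\end{equation}
where $u_k$ is bounded in $L^2$ and $\int(1-\chi)u_k^2\to0$. After
passing to a subsequence, $X_k\to X$ weakly in $W^{1,2}$ and strongly in
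$L^2$, and $u_k\to u$ weakly in $L^2$. Then $X\perp\kk$, $\|X\|_2=1$, and
$u$ vanishes outside $N$.

Let $E$ be a smooth transverse tensor on $U$, let
$\psi\in C_c^\infty(U)$, and let $m\neq0$ be an integer. When we
integrate by parts, transversality removes the derivative of the phase:
\begin{equation}
\int\psi\,e^{im\lambda_k\phi}\langle E,\D X_k\rangle
=-\int e^{im\lambda_k\phi}\langle\dv(\psi E),X_k\rangle
\longrightarrow0.
\label{eq:test}
\end{equation}
The limit is zero because $X_k$ converges strongly and
$e^{im\lambda_k\phi}\to0$ weakly.

First take $E=P_\xi$. By \eqref{eq:P},
$\langle P_\xi,\widehat{T_\lambda}\rangle=T(\xi,\xi)$, which is positive
and independent of $\lambda$. Equations \eqref{eq:Xk} and \eqref{eq:test}
therefore give
\begin{equation}
u_ke^{im\lambda_k\phi}\longrightarrow0
\quad\text{weakly in }L^2(U),\qquad m\neq0.
\label{eq:nofreq}
\end{equation}
The oscillating part of $\widehat{T_{\lambda_k}}$ consequently disappears
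in the weak limit of \eqref{eq:Xk}, and $\D X=u\Th$.

Next take $E=A$, for which
$\langle A,\widehat{T_\lambda}\rangle=Q(A,T_\lambda)=-a\cos(\lambda\phi)$.
The real part of \eqref{eq:test} with $m=1$, together with
\eqref{eq:nofreq} for $m=2$, gives
\[
0=\lim_k\int\psi\,a\,u_k\cos^2(\lambda_k\phi)=\frac12\int\psi\,a\,u.
\]
Thus $au=0$, and $u$ vanishes outside $N\setminus\{a\neq0\}$. Regularity
of $T$ gives $u=0$. Hence $X\in\kk$, contradicting $X\perp\kk$ and
$\|X\|_2=1$.
\end{proof}

\subsection{Making a spiral exact}

\begin{proposition}
\label{prop:step}
Suppose that $T$ is divergence-free on $M$ and regular on
$(D,N\setminus\{a\neq0\})$. Let $K\subset L\setminus U$ be compact. For
all large $\lambda$ there is a smooth divergence-free tensor
$T'_\lambda$ on $M$ such that
\begin{enumerate}
\item[(i)] $Q(T'_\lambda)=Q(T)-a^2$ on $N$, and $T'_\lambda=T$ outside
$D$;
\item[(ii)] $T'_\lambda-T_\lambda\to0$ uniformly on $M$, and with all
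derivatives on $K$, as $\lambda\to\infty$;
\item[(iii)] $T'_\lambda$ is regular on $(D,N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:osc}, $T_\lambda+R_\lambda$ is divergence-free for some
$R_\lambda$ supported in a fixed compact subset of $U$, with
$\|R_\lambda\|_{(\lambda)}=O(\lambda^{-1})$. We have
$|\nabla T_\lambda|=O(\lambda)$ on $D$, and Lemma~\ref{lem:regular} gives
\eqref{eq:coercive} for $T_\lambda$ with a uniform constant. Since
$\lambda^{-1}=o(\lambda^{-1/2})$, we may apply Lemma~\ref{lem:correct} to
$T_\lambda$, with $T_0=T$, $R=R_\lambda$ and $h=0$.

We obtain $X$ and $S$ such that $T_\lambda+S$ is divergence-free on $D$
and $Q(T_\lambda+S)=Q(T)-a^2$ on $N$. Moreover,
\[
\|S\|_\infty=O(\lambda^{-1/2}),\qquad
\|X\|_{1,p}=O(\lambda^{-1}),\qquad
\|X\|_{2,p}=O(1).
\]
On a neighbourhood of $K$, the system \eqref{eq:quasi} does not depend on
$\lambda$. As $X$ is bounded in $C^{1,1/2}$, the Schauder estimates bound
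all derivatives of $S$ there. By interpolation, $S\to0$ with all
derivatives on $K$.

If $\partial D$ is empty, put $T'_\lambda=T_\lambda+S$. Otherwise we cut
$S$ off. Fix a closed collar of $\partial D$ disjoint from $L$, and a
smooth function $\kappa$ on $D$ which equals $1$ near $\partial D$ and is
supported in the collar, away from its inner boundary. Since $\dv S=0$ on
the collar, the field $\zeta=\dv(\kappa S)$ is supported in a fixed
compact subset of the interior of the collar.

Let $Y$ be a Killing field on a component of the collar. It extends
smoothly to the boundary, because $(Y,\nabla Y)$ satisfies a linear
ordinary differential equation along curves. On this component,
\[
\int\langle\zeta,Y\rangle
=\int_{\partial D}S(\nu,Y)-\int\kappa\langle S,\D Y\rangle=0.
\]
Delay's theorem gives a smooth tensor $R'$, supported in the collar, with
$\dv R'=\zeta$. By \eqref{eq:delay} and the last part of
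Proposition~\ref{prop:est}, we may take $\|R'\|_{C^1}=O(\lambda^{-1})$.
The tensor
\[
T'_\lambda=T_\lambda+(1-\kappa)S+R',
\]
with $(1-\kappa)S$ extended by zero, is smooth and divergence-free on
$M$, and satisfies (i) and (ii). In both cases, (iii) follows from (ii)
and Lemma~\ref{lem:regular}.
\end{proof}

\subsection{Removing the defect}

Choose $\delta\in(0,\frac1{10})$, depending only on $n$, such that
\begin{equation}
\sqrt{5\delta}\leq a_0,\qquad (n+1)C_1\sqrt{5\delta}\leq\tfrac1{80}.
\label{eq:delta}
\end{equation}

\begin{theorem}
\label{thm:small}
If $f$ is smooth and $|f|\leq\delta$, then \eqref{eq:main} has a solution
$T\in\Pos$. If $M$ is closed, this solution can be taken regular on
$(M,M)$.
\end{theorem}

\begin{proof}
Let $T_0$ be given by Proposition~\ref{prop:approx}, and put
$d_0=Q(T_0)-f$, so that $\delta<d_0<4\delta$. Take a star cover $(U_i)$
with phases $\phi_i$. Choose $\vartheta_i\in C_c^\infty(U_i)$ such that
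at every point at least one of them equals $\pi/2$, and set
\[
c_0=1,\qquad c_i=\prod_{j\leq i}\cos\vartheta_j,\qquad
K_i=M\setminus\bigcup_{j\geq i}U_j.
\]
The sets $\{c_i=0\}$ and $K_i$ are compact. Any given compact set lies in
both of them for all large $i$, unless the cover is finite, in which case
the last $c_i$ vanishes identically.

We construct divergence-free tensors $T_i\in\Pos$ and smooth functions
$d_i$ such that
\begin{equation}
Q(T_i)=f+c_i^2d_i,\qquad 0<d_i<5\delta,
\label{eq:induction}
\end{equation}
and $T_i$ is regular on $(D_i,N_i)$ for some compact neighbourhood $N_i$
of $\{c_i=0\}$. For $i=0$, take $N_0=\varnothing$ and any $D_0$.

Given $T_{i-1}$, put
\[
a_i=c_{i-1}\sin\vartheta_i\,\sqrt{d_{i-1}}\in C_c^\infty(U_i).
\]
Then $|a_i|\leq\sqrt{5\delta}\leq a_0$, and
\[
Q(T_{i-1})-a_i^2=f+c_i^2d_{i-1}.
\]
If $c_i$ vanishes at a point where $c_{i-1}$ does not, then $a_i\neq0$
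there. Hence $\{c_i=0\}$ lies in the open set
$\inter N_{i-1}\cup\{a_i\neq0\}$. Choose $\chi_i$ compactly supported in
this set and equal to $1$ near $\{c_i=0\}$, and put $N_i=\{\chi_i=1\}$.
Let
\[
L_i=\supp\chi_i\cup\overline U_i\cup K_i,
\]
and choose $D_i\supset D_{i-1}$ containing $L_i$ in its interior. If $M$
is closed, take $D_i=M$.

Since $N_i\setminus\{a_i\neq0\}\subset N_{i-1}$,
Proposition~\ref{prop:step} applies to $T_{i-1}$. Let $T_i$ be the
resulting tensor, for a frequency $\lambda$ to be chosen, and define
\[
d_i=d_{i-1}+c_i^{-2}\bigl(Q(T_i)-Q(T_{i-1})+a_i^2\bigr).
\]
The bracket vanishes on $N_i$ and outside $D_i$, and tends uniformly to
zero as $\lambda\to\infty$. Thus $d_i$ is smooth, and for large $\lambda$
we have
\[
|d_i-d_{i-1}|\leq2^{-i}\delta,\qquad
|T_i-T_{i-1}|\leq C_1|a_i|+\tfrac1{80}2^{-i},\qquad
\|T_i-T_{i-1}\|_{C^i(K_i)}\leq2^{-i}.
\]
The first inequality preserves \eqref{eq:induction}. At most $n+1$ of the
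$a_j$ are non-zero at any point, so the second inequality and
\eqref{eq:delta} give $|T_i-T_0|\leq\frac1{40}$. Hence $T_i\in\Pos$, which
completes the induction.

If $M$ is closed, the process ends after finitely many steps with $c_i=0$
and $N_i=M$. Otherwise, the third inequality shows that $T_i$ converges
smoothly on compact sets. The limit lies in $\Pos$ and solves
\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} for smooth data]
If $f=0$, take $W=0$. Otherwise, put $\tau^2=\delta^{-1}\sup|f|$ and let
$T$ be the solution given by Theorem~\ref{thm:small} for $\tau^{-2}f$.
Then $W=\tau\Th$ satisfies both equations. Since $T\in\Pos$, we have
$|W|^2\leq C_n\sup|f|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Theorem~\ref{thm:A} with $f=(n-1)\Lambda-\Scal_g$. By
Choquet-Bruhat's theorem \cite{FB,CB}, every smooth solution of the
Lorentzian constraints is induced on a Cauchy hypersurface of a globally
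hyperbolic spacetime with $\Ric_{\bar g}=\Lambda\bar g$.
\end{proof}

\begin{corollary}[Arbitrary sources]
\label{cor:sources}
Let $M$ be closed, with $n\geq3$. Given a smooth function $f$ and a
smooth vector field $\zeta$, the system
\[
\dv T=\zeta,\qquad Q(T)=f
\]
has a smooth solution if and only if $\zeta$ is $L^2$-orthogonal to all
Killing fields.
\end{corollary}

\begin{proof}
Necessity follows by integration by parts. Conversely, the operator
$\dv\D$ is elliptic and self-adjoint with kernel $\kk$, so
$\zeta=\dv R_0$ for some smooth $R_0$. Let $T_*$ be the regular solution
of Theorem~\ref{thm:small} with right-hand side zero. For large $\tau$,
apply Lemma~\ref{lem:correct} to $T_*$ with $D=L=M$, $\chi=1$,
$\lambda=1$, $R=\tau^{-1}R_0$ and $h=\tau^{-2}f$. Then $\tau(T_*+S)$ is a
solution.
\end{proof}

\section{Analytic data and Riemannian extension}
\label{sec:analytic}

The construction above uses cut-off functions, so its output is not
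analytic. On a closed manifold, regularity allows us to move to a nearby
analytic solution.

\begin{proof}[Completion of the proof of Theorem~\ref{thm:A}]
Let $M$ be closed, and let $g$ and $f$ be analytic. After scaling, we may
assume that $|f|\leq\delta$. Let $T_*\in\Pos$ be a solution which is
regular on $(M,M)$, and take $D=L=M$ and $\chi=1$.

Finite sums of eigentensors of $\nabla^*\nabla$ are analytic and dense in
$C^\infty$. Hence there are analytic symmetric tensors $T_1$ arbitrarily
close to $T_*$ in $C^1$. Inequality \eqref{eq:coercive} for $T_*$ passes,
with twice the constant, to all tensors uniformly close to $T_*$. For
$T_1$ close enough, we can therefore apply Lemma~\ref{lem:correct} to
$T_1$ with
\[
T_0=T_*,\qquad\lambda=1,\qquad R=T_*-T_1,\qquad h=f-Q(T_1).
\]
Both $h$ and $\dv R=-\dv T_1$ are analytic. Thus $T_1+S$ is an analytic
solution of \eqref{eq:main}. It is as close to $T_*$ as we wish, so the
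bound on $W$ persists after enlarging $C_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Theorem~\ref{thm:A}, with $f=\Scal_g-(n-1)\Lambda$, gives an analytic
solution $W$ of the Riemannian constraints. Koiso's theorem \cite{Koiso},
as stated in \cite[Theorem~2.1]{AMM}, associates to any such analytic
data a metric $dt^2+g_t$ near $\{0\}\times M$ with Einstein constant
$\Lambda$, initial metric $g$ and shape operator $W$. Since $M$ is
compact, its domain contains a product $(-t_0,t_0)\times M$.
\end{proof}

\appendix

\section{Elliptic estimates for oscillating coefficients}
\label{app}

Here we prove Proposition~\ref{prop:est}. We freeze the coefficients of
$T_0$ on small balls and treat $T-T_0$ as a perturbation. The radius of
the balls depends on $T_0$, but the admissible size of the perturbation
does not.

\subsection{Constant coefficients}

Fix $x_0\in\inter D$ and use normal coordinates at $x_0$. Let $\mathbf A$
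be the constant coefficient tensor associated with the quadratic form
\[
\partial Y\longmapsto
\langle\pi_{T_0}(x_0)\operatorname{sym}\partial Y,
\operatorname{sym}\partial Y\rangle.
\]
By Lemma~\ref{lem:alg}(ii) and \eqref{eq:energy}, it satisfies the
Legendre--Hadamard condition with bounds depending only on $n$.

Put $q=2n/3$. Then $2\leq q<p$ and $1/q=1/p+1/n$. Plancherel's theorem,
the Mikhlin multiplier theorem and the Hardy--Littlewood--Sobolev
inequality give a constant $C_0=C_0(n)$ such that, for compactly
supported $Y$ on $\R^n$,
\begin{align}
\|\partial Y\|_2^2&\leq C_0\int\langle\mathbf A\,\partial Y,\partial Y\rangle,
\label{eq:A1}\\
\|\partial Y\|_p&\leq C_0\bigl(\|G\|_p+\|G'\|_q\bigr)
\quad\text{if }\dv(\mathbf A\,\partial Y)=\dv G+G',
\label{eq:A2}\\
\|\partial^2Y\|_p&\leq C_0\|\dv(\mathbf A\,\partial Y)\|_p.
\label{eq:A3}
\end{align}

\subsection{Interior estimates}

For $T$ within $\frac1{80}$ of $\Pos$, the map $T\mapsto\pi_T$ is
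Lipschitz, with a constant depending only on $n$. If
$|T-T_0|\leq\eta$, the leading coefficients of $\dv\pi_T\D$ therefore
differ from $\mathbf A$ by at most $C(n)\eta$ on a ball about $x_0$ whose
radius is independent of $T$. We fix $\eta$ so that
$C_0C(n)\eta\leq\frac12$. In divergence form, the lower-order
coefficients are bounded independently of $T$. In non-divergence form,
they are bounded by $C(1+\|\nabla T\|_\infty)$.

Since $T$ is smooth, a solution of \eqref{eq:weak} lies in
$W^{2,p}_{\mathrm{loc}}(\inter D)$ by elliptic regularity
\cite{Morrey66}. Let $\psi$ be a cut-off function supported in the ball,
and apply \eqref{eq:A1}--\eqref{eq:A3} to $Y=\psi X$. In each case, the
term arising from the variation of the leading coefficients is absorbed
by the left-hand side. We obtain
\begin{align*}
\|\psi X\|_{1,2}^2&\leq C\bigl(\E_T(X)+\|X\|_2^2\bigr),\\
\|\psi X\|_{1,p}&\leq C\bigl(\|F\|_p+\|X\|_{1,q}\bigr),\\
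\|\psi X\|_{2,p}&\leq C\bigl(\|F\|_{1,p}
+(1+\|\nabla T\|_\infty)\|X\|_{1,p}\bigr).
\end{align*}
The first of these holds for all $X\in W^{1,2}(D)$. In the second, we
used the Sobolev embedding $W^{1,q}\subset L^p$.

\subsection{The boundary and the global estimates}

On $D\setminus L$ we have $\chi=0$ and $F=0$. There \eqref{eq:weak} is
the homogeneous traction problem for the operator $\dv\D$ of linear
elasticity, which does not involve $T$. For a cut-off $\psi$ supported in
$D\setminus L$, Korn's inequality gives the first of the three estimates
above. Regularity up to the boundary for the traction problem \cite{ADN}
shows that solutions are smooth on any closed collar disjoint from $L$,
with $\|X\|_{C^k}\leq C_k\|X\|_{1,2}$.

Summing over a finite partition of unity now gives \eqref{eq:garding} and
\eqref{eq:W2p}, together with
\[
\|X\|_{1,p}\leq C\bigl(\|F\|_p+\|X\|_{1,q}\bigr).
\]
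Since $2\leq q<p$, we have
$\|X\|_{1,q}\leq\eps\|X\|_{1,p}+C_\eps\|X\|_{1,2}$ for every $\eps>0$.
Taking $\eps$ small gives \eqref{eq:W1p} and proves
Proposition~\ref{prop:est}.

\section*{AI use}

This article, including its proofs, was produced by a large language
model.

\end{document}
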